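# Random polygons, grid knots and petal knots are knotted with exponentially high probability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join $n$ independent uniform points of a cube in cyclic order. We prove that the resulting knot has genus at least $cn/\log n$ with probability at least $1-e^{-cn}$. This settles the Frisch–Wasserman–Delbrück conjecture for Millett's uniform random polygons. The same estimate holds for random grid diagrams and for the Petaluma model, where the known bound on the probability of the unknot was $O(n^{-1/10})$.

## 1. Introduction

The Frisch–Wasserman–Delbrück conjecture says that a long random closed curve is knotted with probability tending to one. It is known for lattice polygons [SW, Pi], Gaussian and equilateral random walks [DPS, Di], and planar diagrams [Ch]. These proofs find a small knotted arc in a ball that the rest of the curve avoids. That approach has not worked when the steps are as long as the region containing the curve. There are three standard models of this kind [EZ].

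* **Polygon model.** Let $\mu$ be an absolutely continuous probability measure on $\mathbb R^3$ whose support has nonempty interior. The knot $K_n$ is the closed polygon with independent vertices $v_1,\dots,v_n$ of law $\mu$. The uniform measure on a cube gives Millett's uniform random polygon [Mi]. A Gaussian measure gives the model of [KR].
* **Grid model.** $K_n$ is given by a uniformly random $n\times n$ grid diagram with one component.
* **Petal (Petaluma) model.** For odd $n$, $K_n$ is given by the $n$-petal diagram whose strand heights form a uniformly random permutation.

**Previous results.** Even-Zohar, Hass, Linial and Nowik [EHLN] proved that each knot type has probability at most $8k^{-1/10}$ in the model with $2k+1$ petals. They listed the conjecture as open for grid diagrams and for uniform random polygons. Witte [Wi] then proved it for grid diagrams. I know of no bound better than a power of $n$ in either model. For uniform random polygons there are results on linking [AB], but to my knowledge it has remained open whether the probability of the unknot tends to zero.

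Write $g(K)$ for the Seifert genus of $K$.

**Theorem 1.** *In each of the three models there is $c>0$ such that, for all sufficiently large $n$,*
$$\mathbb P\big(g(K_n)\le cn/\log n\big)\le e^{-cn}.$$
*In particular, every fixed knot type $K$ satisfies $\mathbb P(K_n=K)\le e^{-cn}$ for $n\ge n_0(K)$, with $c$ independent of $K$.*

Unlike the polynomial bound of [EHLN], this bound is not asserted for knots whose genus exceeds $cn/\log n$. I do not claim that either rate is optimal.

**Method.** The idea comes from de Marreiros's work on three-dimensional domino tilings [Ma]. There a bottleneck yields an invariant with values in a free group. A random tiling contains linearly many blocks that can be resampled. The invariant is therefore a random walk on a nonamenable group, interrupted by deterministic steps, and it takes any given value with exponentially small probability.

Our bottlenecks are six linked slipknots tied in the curve itself. We show that their loops can be closed up into rings that avoid a suitable part of any Seifert surface. The curve then spells a word in a free group as it passes through the rings, and low genus forces this word to cancel. The random walk estimate is used twice: to show that the slipknots cannot slip, and to rule out the cancellation.

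Besides elementary topology, we use the following facts.

* **(F1)** The complement of a nonsplit link in $S^3$ has contractible universal cover [Pa].
* **(F2)** Let $\nu$ be a probability measure on a countable nonamenable group $\Lambda$. If its support contains $1$ and generates $\Lambda$, then convolution by $\nu$ has norm less than $1$ on $\ell^2(\Lambda)$. This is Kesten's theorem [Ke], applied to the symmetric measure $\check\nu*\nu$.
* **(F3)** The petal permutation $(1,3,5,2,4)$ gives a trefoil, and every three-petal knot is trivial. Deleting two adjacent entries with consecutive values from a petal permutation preserves the knot type [EHLN, CGHS].

All curves and surfaces are tame.

## 2. Rings and words

For $1\le j\le6$, let $\Pi_j$ be the plane $y=0$ if $j$ is odd and the plane $x=0$ if $j$ is even. Define squares, with fixed orientations, by
$$D_j=\{(x,y,z)\in\Pi_j:\ |x|+|y|+|z-3j-2|\le2\},\qquad R_j=\partial D_j .$$
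Thus $D_j$ occupies the heights $[3j,3j+4]$. The rings $R_j$ are more than $1/2$ apart, and $\operatorname{lk}(R_j,R_{j+1})=\pm1$.

Fix $0<\varepsilon<1/10$. Let $V_j$ be the closed $\varepsilon$-neighbourhood of $R_j$. These are disjoint solid tori. Let $B_j$ be the closed ball of radius $\varepsilon/2$ centred at $(0,0,3j)$ if $j\le3$, and at $(0,0,3j+4)$ if $j\ge4$. Put $S_j=\partial B_j$.

In the indices $j\pm1$, $j\pm2$, $j\pm3$, **take the upper sign when $j\le3$ and the lower sign when $j\ge4$.** The three sets
$$B_j,\qquad D_{j\pm1}\cup V_{j\pm1},\qquad D_{j\pm3}\cup V_{j\pm3}$$
lie in horizontal slabs that are more than $1$ apart.

Let $K$ be an oriented polygonal knot that is transverse to the spheres $S_j$ and meets the planes $\Pi_j$ in finitely many points. An *admissible surface for $k$* is a compact oriented embedded surface that agrees with $D_k$ outside $V_k$, has as its boundary a knot in $\operatorname{int}V_k\setminus K$, and meets $K$ in finitely many points.

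Every knot $R'\subset\operatorname{int}V_k\setminus K$ that generates $H_1(V_k)$ bounds an admissible surface. Indeed, suitably oriented, $R'$ is homologous in $V_k$ to $D_k\cap\partial V_k$, so these two curves cobound an oriented surface in $V_k$.

A *$j$-reading* is a pair $(E_a,E_b)$ of admissible surfaces for $j\pm1$ and $j\pm3$ respectively. Given a reading, a path $\gamma$ spells a word $w(\gamma)$. We record $a^{\pm1}$ at each crossing of $E_a$ and $b^{\pm1}$ at each crossing of $E_b$, according to its sign. Points where the path only touches a surface are ignored. Since the two surfaces are disjoint, this defines a homomorphism
$$\pi_1\big(S^3\setminus(\partial E_a\cup\partial E_b)\big)\longrightarrow F_2=\langle a,b\rangle .$$
Equalities between words are meant in $F_2$ unless stated otherwise.

Suppose the unreduced cyclic word $w(K)$ has $q$ letters. An occurrence of a letter is *persistent* if no subword of length at most $q$ that begins or ends with this occurrence is trivial.

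**Lemma 2.** *In the bi-infinite periodic word obtained by repeating $w(K)$, every finite subword containing a persistent letter is nontrivial.*

*Proof.* The periodic word traces a path $(x_i)_{i\in\mathbb Z}$ in the Cayley tree, with $x_{i+q}=Wx_i$ for some $W\in F_2$. Let the persistent letter be the edge $e=x_0x_1$. Removing $e$ leaves two half-trees $H^-\ni x_0$ and $H^+\ni x_1$. Persistence gives
$$x_1,\dots,x_q\in H^+,\qquad x_{1-q},\dots,x_0\in H^- .$$
Hence $W\ne1$, and so $We\ne e$. Since $x_q\in H^+$, the edge $We$ lies in $H^+$. Since $x_1\in WH^-$, the edge $e$ lies in $WH^-$. It follows that $WH^+\subset H^+$, and therefore $W^{-1}H^-\subset H^-$. Thus $x_i\in H^+$ for all $i\ge1$ and $x_i\in H^-$ for all $i\le0$. ∎

A *$j$-lasso* is a subarc $\tau_1\beta\tau_2$ of $K$ with the following properties.

1. The arcs $\tau_1,\tau_2$ are components of $K\cap B_j$. No properly embedded disc in $B_j$ that is disjoint from them separates them.
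2. The arc $\beta$ lies in $\operatorname{int}V_j$ and meets $B_j$ only at its ends. Closed up by a path in $B_j$, it generates $H_1(V_j)$.

Other parts of $K$ may pass through $B_j$ and $V_j$ in any manner. The lasso is *locked* if, for every $j$-reading, each component of $K\setminus B_j$ adjacent to $\tau_1$ or $\tau_2$ carries a persistent letter.

## 3. The topological theorem

**Theorem 3.** *Suppose $K$ has a locked $j$-lasso for each $j=1,\dots,6$. Then there are a $1$-reading and a partition of $K$ into at most $24g(K)+1$ arcs, grouped into singletons and pairs, such that:*

* *the word of each singleton is a power of $a$ or of $b$;*
* *each pair $I,I'$ satisfies $w(I)w(I')=1$.*

*Proof.* Fix the six lassos. Let $\beta_j$ be the middle arc of the $j$th, and let $P_j\subset S_j$ be the four endpoints of its arcs $\tau_1,\tau_2$.

Take a connected Seifert surface $\Sigma$ of genus $g=g(K)$ that is transverse to the spheres. Each $\Sigma\cap S_j$ consists of disjoint circles and arcs, and the arcs end on $K$. Call one of these circles *dividing* if it has points of $P_j$ on both sides.

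**Step 1: closing a lasso.** *Let $\Sigma'\subset\Sigma$ be a compact subsurface such that $\Sigma'\cap S_k$ is a union of arcs and nondividing circles of $\Sigma\cap S_k$. Then there is a knot $R_k'\subset\operatorname{int}V_k$ that generates $H_1(V_k)$ and misses $\Sigma'\cup K$.*

No circle of $\Sigma'\cap S_k$ separates the ends of $\beta_k$. These ends therefore lie in the same complementary region of the circles. Removing disjoint embedded arcs does not disconnect that region. So the ends are joined by a simple path in $S_k$ whose interior misses $\Sigma'\cup K$.

The union of this path with $\beta_k$ generates $H_1(V_k)$. It meets $\Sigma'\cup K$ only along $\beta_k\subset\partial\Sigma$. Push it slightly off $K$, in the direction pointing out of $\Sigma$.

**Step 2: no dividing circle bounds a disc in $\Sigma$.**

Suppose otherwise, and choose an innermost such disc $\Delta$, with boundary $C\subset S_j$. Then $\Delta$ misses $K$, and all its other intersections with the spheres are nondividing circles. Step 1 gives knots
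$$R'_{j\pm1},\qquad R'_{j\pm2},\qquad R'_{j\pm3}$$
that miss $\Delta\cup K\cup B_j$. Consecutive ones have linking number $\pm1$, so they form a nonsplit link. Let $Y$ be its complement. By (F1), the universal cover $\widetilde Y$ is contractible. Choose a $j$-reading whose surfaces are bounded by $R'_{j\pm1}$ and $R'_{j\pm3}$.

Lift $B_j$ to a ball $\widetilde B\subset\widetilde Y$, which we identify with $B_j$. Lift $\Delta$ so that its boundary is $C\subset\partial\widetilde B$. Cut the lifted disc along $\partial\widetilde B$, and let $Q$ be the piece containing $C$. This is a compact planar surface. Its boundary consists of $C$ and some nondividing circles.

*Suppose $Q$ lies inside $\widetilde B$.* Each nondividing boundary circle bounds a disc on $\partial\widetilde B$ that misses $P_j$, and hence also misses $C$. Cap off these circles, innermost first, pushing each cap slightly into the ball. The result is a properly embedded disc with boundary $C$ that misses $\tau_1\cup\tau_2$. It has points of $P_j$ on both sides, so it separates $\tau_1$ from $\tau_2$. This contradicts the definition of a lasso.

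*Suppose $Q$ lies outside $\widetilde B$.* Choose $p,p'\in P_j$ on opposite sides of $C$. From each of these points, follow the lift of $K$ away from $\widetilde B$ forever. The two resulting rays have three properties.

* They miss $Q$, because $\Delta$ misses $K$.
* They are proper. By Lemma 2 we have $w(K)\ne1$, so $K$ has infinite order in $\pi_1(Y)$.
* They never return to $\widetilde B$. A returning segment, closed up in $\widetilde B$, would project to a null-homotopic loop in $Y$. Since $B_j$ misses both surfaces of the reading, the segment would spell a trivial word. But the lasso is locked, so this word contains a persistent letter, contrary to Lemma 2.

Join $p$ to $p'$ through the interior of $\widetilde B$. Together with the rays, this gives a proper line $\Gamma$ in $\widetilde Y$.

Colour the regions of $\partial\widetilde B\setminus\partial Q$ alternately black and white. The black regions and $Q$ form a compact $2$-cycle modulo $2$. Exactly one of $p,p'$ is black, because $C$ is the only component of $\partial Q$ that separates them. Hence $\Gamma$ crosses this cycle exactly once. This is impossible, since $H_2(\widetilde Y;\mathbb Z/2)=0$.

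**Step 3: reading the surface.**

Cut $\Sigma$ along all dividing circles, and let $\Sigma_0$ be the piece containing $K$. By Step 2 no other piece is a disc, so $\chi(\Sigma_0)\ge1-2g$. Trim thin collars from the new boundary circles, so that they miss the spheres. Each of them still has diameter less than $1$.

Now $\Sigma_0$ contains no dividing circle. Step 1 gives knots $R_2',R_4'$ that miss $\Sigma_0$. Choose a $1$-reading $(E_a,E_b)$ bounded by them. Perturb $\Sigma_0$ to be transverse to these surfaces, without changing the word of $K$. The intersection consists of disjoint circles and properly embedded arcs. Each boundary circle of $\Sigma_0$ other than $K$ meets at most one of $E_a,E_b$.

Call an arc *essential* if it does not cut a disc off $\Sigma_0$. Disjoint essential arcs fall into at most $6g$ parallelism classes. Indeed, the number of classes is at most $-3\chi(\Sigma_0)$ when $\chi(\Sigma_0)<0$, at most one for an annulus, and zero for a disc.

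Enclose the classes in disjoint rectangles, each with two ends on $\partial\Sigma_0$ and two sides that miss $E_a\cup E_b$. The boundary of a rectangle is null-homotopic in $\Sigma_0$, so the words of its two ends are mutually inverse. If both ends lie on $K$, we pair them. If only one does, its word is a power of $a$ or of $b$.

The rest of $K$ consists of gaps between ends of rectangles. An intersection arc with an endpoint in a gap cuts off a disc that contains no rectangle. Its other endpoint therefore lies in the same gap. These arcs match the letters of the gap in a noncrossing way, each with an inverse letter. Thus the word of every gap is trivial.

There are at most $12g$ ends on $K$ and at most $12g$ gaps between them. If no rectangle meets $K$, then $w(K)=1$ and one arc suffices. ∎

The last step is the standard use of surfaces to solve equations in free groups; see [Cu].

## 4. A pattern that contains a lasso

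### Coordinates for the models

We realize grid and petal knots as arc presentations. Let $z_1,\dots,z_n$ be independent and uniform in $[0,25]$, and put $v_i=(0,0,z_i)$. Indices are cyclic. Given angles $\theta_i$, put
$$v_i'=\Big(r_i\cos\theta_i,\ r_i\sin\theta_i,\ \frac{z_i+z_{i+1}}2\Big),\qquad r_i=\frac{|z_i-z_{i+1}|}2 .$$
Let $K_n$ be the closed polygon $v_1v_1'v_2v_2'\cdots v_nv_n'$. The arc $v_iv_i'v_{i+1}$ lies in the half-plane, or *page*, of angle $\theta_i$. Its edges make an angle $\pi/4$ with the axis.

Independent uniform angles give the grid model [Cr]. The angles
$$\theta_i=1+i(\pi+\pi/n)$$
give the petal model ([Ad]; see also [Ve, §2]). The added constant $1$ keeps the pages out of the planes $\Pi_j$.

In the polygon model, let $v_i'$ be the midpoint of $v_iv_{i+1}$. After a translation and a dilation, assume that the support of $\mu$ contains the ball of radius $100$ about the origin.

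Let $Z_i$ denote $v_i$, $(z_i,\theta_i)$ or $z_i$ in the polygon, grid or petal model respectively. The $Z_i$ are independent. The *piece* $\gamma_i=v_{i-1}'v_iv_i'$ depends only on $Z_{i-1},Z_i,Z_{i+1}$. The general position assumptions of Section 2 hold almost surely.

### The pattern

Fix $j\le3$ and an integer $L\ge1$. Take distinct heights $h_{-L-1},\dots,h_{L+12}$ as follows, where "near" means within $\varepsilon/10$.

* The heights $h_1,\dots,h_4,h_6,\dots,h_{10}$ are near $3j$, and $h_5$ is near $3j+4$.
* Each of the sequences $h_0,h_{-1},\dots$ and $h_{11},h_{12},\dots$ is alternately near $3j+10$ and near $3j+4$, starting near $3j+10$.
* The relative order of $(h_0,\dots,h_{10})$ is
$$(11,3,7,1,5,10,9,6,2,8,4).\tag{1}$$

Join the axis points of heights $h_i$ and $h_{i+1}$ by a two-edge arc as above, in the page of angle $\phi+i(\pi+\eta)$. We require $0<\eta<1/10$, and that all these pages lie within angle $\varepsilon/10$ of $\Pi_j$. The *pattern* is the part of this path between its first and last off-axis vertices.

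For $j\ge4$, use the heights $25-h_i$, where the $h_i$ are as for $7-j$, and use pages close to $\Pi_j$.

**Lemma 4.** *If $K$ contains the pattern, then the pattern contains a $j$-lasso $\tau_1\beta\tau_2$. For all $j$-readings, the pattern spells the same reduced word*
$$u_-\,x_1x_2x_3\,u_+ .$$
*Its letters alternate between $a^{\pm1}$ and $b^{\pm1}$, and each of $u_-,u_+$ has $L$ letters. The letters $x_1,x_2,x_3$ lie on the components of $K\setminus B_j$ immediately before $\tau_1$, between $\tau_1$ and $\tau_2$, and immediately after $\tau_2$. These properties persist under sufficiently small perturbations of the vertices.*

*Proof.* We treat $j\le3$; the other case is a mirror image.

The pattern meets $B_j$ in an arc $\tau_1$ through the heights $h_1,\dots,h_4$ and an arc $\tau_2$ through $h_6,\dots,h_{10}$. The arc $\beta$ between them goes up to $h_5$ and returns in a nearly opposite page. It runs once around $V_j$.

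Let $J_1$ be the closed arc presentation with heights $h_0,\dots,h_4$ and the pages numbered $0,\dots,4$. Define $J_2$ in the same way from $h_0,\dots,h_{10}$. Since all edges make the same angle with the axis,
$$J_1\cap B_j=\tau_1,\qquad J_2\cap B_j=\tau_1\cup\tau_2 .$$
In both knots the pages have the cyclic order $0,2,4,\dots,1,3,\dots$ of a petal presentation.

The permutation of $J_1$ is $(5,2,4,1,3)$, so $J_1$ is a trefoil by (F3). The permutation of $J_2$ is (1). Deleting successively $(10,9)$, $(5,6)$, $(1,2)$ and $(7,8)$ leaves three entries, so $J_2$ is the unknot.

Suppose a disc in $B_j$ separated $\tau_1$ from $\tau_2$. Then $\tau_1$ would give a connected summand of $J_2$, so it would be unknotted in $B_j$. Replacing $\tau_1$ by a straight chord would then preserve the knot type of $J_1$. But the resulting polygon has five edges, and every pentagon is unknotted. This contradiction shows that $\tau_1\beta\tau_2$ is a lasso.

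The pages are nearly perpendicular to $\Pi_{j+1}=\Pi_{j+3}$. Hence a point of the pattern within $\varepsilon$ of that plane is within $3\varepsilon$ of one of its axis vertices. Those vertices are more than $1/2$ from $R_{j+1}\cup R_{j+3}$. So the pattern misses $V_{j+1}\cup V_{j+3}$, and its word does not depend on the reading.

The pattern crosses that plane exactly at its axis vertices. Heights near $3j$ give no letter, heights near $3j+4$ give $a^{\pm1}$, and heights near $3j+10$ give $b^{\pm1}$. Take $x_1,x_2,x_3$ to be the letters at $h_0,h_5,h_{11}$.

Finally, a small perturbation preserves the isotopy type of the tangle in $B_j$, the stated containments and disjointness, and the sequence of crossings. ∎

For each $j$ choose a *window*, that is, a cyclic interval of $\lfloor\varepsilon n/20\rfloor$ indices. In the petal model choose it so that its pages lie within angle $\varepsilon/10$ of $\Pi_j$. In the other models any choice will do.

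> **(P)** For each $L$ there are $N\ge L$ and $p>0$, independent of $n$, with the following property. For large $n$, any $N$ consecutive variables $Z_i$ in the window produce, with probability at least $p$, an arc that satisfies the conclusions of Lemma 4.

In the petal model the pages already have the required form, with $\eta=\pi/n$, and we prescribe only $2L+14$ heights. In the other two models, fix one pattern and ask the variables to lie in a small neighbourhood of the values that produce it. We call all the resulting arcs patterns.

## 5. The random walk estimate

The reading in Theorem 3 depends on the whole knot. We therefore need an estimate that holds for all readings at once. Fix $j$, and put $\Pi=\Pi_{j\pm1}$.

Let $m=\lfloor n/3\rfloor$. Divide $K_n$ into $m$ *blocks* $\gamma_{3k-1}\gamma_{3k}\gamma_{3k+1}$, adding any leftover pieces to the last block. A block has at most ten straight segments. Nonadjacent blocks depend on disjoint sets of variables.

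Pass from $F_2$ to its nonamenable quotient
$$\Lambda=\langle a,b\mid a^3=b^3=1\rangle .$$
Let $\Omega\subset\Lambda$ be the finite set of products of at most $20$ powers of the generators. The surfaces of a reading lie in disjoint horizontal slabs, so a straight segment spells $a^rb^s$ or $b^sa^r$. Hence every subarc of a block spells an element of $\Omega$, in every reading.

Let $\xi_k\in\Lambda$ be the element that block $k$ spells with respect to the flat squares $D_{j\pm1},D_{j\pm3}$. Call the block *dirty* if it meets $V_{j\pm1}\cup V_{j\pm3}$. Put
$$O_k=\begin{cases}\Omega&\text{if block $k$ is dirty,}\\ \{\xi_k\}&\text{otherwise.}\end{cases}$$
In every reading, block $k$ spells an element of $O_k$.

Given $\delta\in(0,1/4)$, call a block of the petal model *exceptional* if one of its pages lies within angle $\delta/100$ of $\Pi$. The other models have no exceptional blocks. For large $n$ there are at most $\delta m/10$ exceptional blocks. They lie at least $m/10$ blocks from the window, because $\Pi$ is perpendicular to $\Pi_j$. Consequently:

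> **(E)** An arc that starts in the window and meets $T$ blocks meets at most $\delta T$ exceptional blocks.

A *system* is a deterministic finite list of equations in $\Lambda$. Each says that an ordered product of unknowns equals a prescribed element, and each unknown occurs only once in the whole system. An unknown is either *free*, and ranges over $\Omega$, or is attached to a nonexceptional block $k$, and ranges over $O_k$. No two unknowns are attached to the same block.

**Lemma 5.** *There are $\lambda\in(0,1)$, $A>1$, $\delta$ and $\varepsilon$, depending only on the model, such that the following holds for large $n$. A system with $T$ unknowns, at most $2\delta T+d$ of them free, has a solution with probability at most*
$$A^d\lambda^{T/2}.$$
*The same bound holds after conditioning on any variables $Z_i$ on which the attached blocks do not depend.*

*Proof.* Let $\mathcal G$ be generated by all the random data except the positions of $v_3,v_6,\dots,v_{3m}$. Given $\mathcal G$, the blocks are independent. Let $\nu_k$ be the conditional law of $\xi_k$. Write $\|\cdot\|$ for the norm of a convolution operator on $\ell^2(\Lambda)$.

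We first show that there is $\rho<1$, independent of $\delta$ and $\varepsilon$, such that for large $n$ and nonexceptional $k$,
$$\mathbb E\|\nu_k\|^3\le\rho^3.\tag{2}$$

In the grid and petal models, suppose that the two pages at $v_{3k}$ lie on opposite sides of $\Pi$. This has probability $1/2$ in the grid model. It is certain for a nonexceptional petal block when $n$ is large. Then $\xi_k=yXy'$, where $y,y'$ are determined by $\mathcal G$. The middle factor $X$ equals $a^{\pm1}$, $b^{\pm1}$ or $1$ with probabilities $4/25$, $4/25$ and $17/25$, the signs being determined by $\mathcal G$. Translations are unitary, so (F2) gives (2).

In the polygon model, suppose that $v_{3k-1}$ and $v_{3k+1}$ lie on opposite sides of $\Pi$. This has positive probability. Again $\xi_k=yXy'$, where $X$ is spelled by $v_{3k-1}v_{3k}v_{3k+1}$. We may place $v_{3k}$ close to an interior point of either square, or close to a point of $\Pi$ outside both. So $X$ takes values $a^{\pm1}$, $b^{\pm1}$ and $1$, each with positive conditional probability. By (F2), $\|\nu_k\|<1$ on this event. This norm is a fixed function of $(v_{3k-1},v_{3k+1})$ and never exceeds $1$, so (2) follows.

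Put $\lambda=(1+\rho)/2$ and $A=|\Omega|/\lambda$. Choose $\delta$ so that $A^{2\delta}\le\lambda^{-1/2}$.

As $\varepsilon\to0$, the probability that a nonexceptional block is dirty tends to zero, uniformly in $n$ and $k$. In the polygon and grid models, this holds because the law of a piece is fixed and the piece almost surely misses the rings. In the petal model, such a block can be dirty only if one of its heights is within $O(\varepsilon/\delta)$ of one of the four points where the two rings meet the axis.

Let $f_k(x)=\mathbb P(x\in O_k\mid\mathcal G)$ for $x\in\Lambda$. Then
$$\|f_k\|\le\|\nu_k\|+|\Omega|\,\mathbb P(\text{block $k$ is dirty}\mid\mathcal G).$$
By Minkowski's inequality, we can fix $\varepsilon$ so small that $\mathbb E\|f_k\|^3\le\lambda^3$. We choose all these constants to work for the six values of $j$.

Consider a system with $u$ free unknowns, and fix their values. Given $\mathcal G$, the expected number of solutions is a product over the equations. Each factor is one value of a convolution of point masses and functions $f_k$. Hence this expectation is at most $\prod_k\|f_k\|$, taken over the attached blocks.

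Split these blocks into three classes, none containing two adjacent blocks. The norms within a class are independent, so Hölder's inequality gives $\mathbb E\prod_k\|f_k\|\le\lambda^{T-u}$. Summing over the values of the free unknowns bounds the probability of a solution by
$$|\Omega|^u\lambda^{T-u}=A^u\lambda^T\le A^d\lambda^{T/2}.$$
The last assertion follows from independence of the $Z_i$. ∎

These constants are fixed from now on.

## 6. Some lassos are locked

**Proposition 6.** *For each $j$, the probability that $K_n$ has no locked $j$-lasso is exponentially small in $n$.*

*Proof.* Choose $L$ so large that
$$\lambda^{L/168}\Big(1+\frac{A^3}{1-\lambda^{1/4}}\Big)\le\frac12.\tag{3}$$
Take $N$ and $p$ from (P), and put $M=\lceil(N+2)/\delta\rceil$.

Inside the window choose linearly many *zones*, each of $N$ consecutive indices. Separate successive zones by at least $M$ blocks that depend on no zone. At most $N+2$ blocks depend on any one zone.

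The zones produce patterns independently, each with probability at least $p$. By Chernoff's inequality, there is $c_1>0$ such that at least $r=\lceil c_1n\rceil$ zones do so, except with exponentially small probability. Condition on all the zone variables, assume this event, and keep the first $r$ patterns.

Say that a pattern *fails forwards* if, in some $j$-reading, an arc that starts at the end of the pattern and runs forwards for less than a full turn spells $u_+^{-1}$. Define *failing backwards* symmetrically.

A pattern that fails in neither direction contains a locked lasso. To see this, suppose a trivial subword of at most one period begins with one of $x_1,x_2,x_3$. The pattern's word is reduced, so this subword has the form $su_+t$, where $su_+$ lies in the pattern and $t$ follows it. The reduced form of $t$ is $u_+^{-1}s^{-1}$. Since the Cayley graph is a tree, some prefix of $t$ equals $u_+^{-1}$. This is a forward failure. Subwords that end with one of the three letters are treated symmetrically.

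It therefore suffices to show that at least $r/2$ patterns fail forwards only with exponentially small probability. The backward case is identical.

The block boundaries cut a failure arc into some number $T\le m+1$ of subarcs, which we call its *size*. The word $u_+$ has $L$ alternating letters, so in $\Lambda$ it is not a product of fewer than $L$ powers of the generators. Hence $T\ge L/20$.

The failure gives a solution of an equation with one unknown for each subarc. Declare an unknown free if its subarc is the first or the last, lies in an exceptional block, or lies in a block that depends on a zone. The two ends and the initial zone account for at most three free unknowns. Zones met later account for at most $(N+2)T/M\le\delta T$. By (E), exceptional blocks account for at most $\delta T$.

By Lemma 5, a specified pattern has a failure arc of size $T$ with probability at most $A^3\lambda^{T/2}$. Disjoint failure arcs use different attached blocks, so their equations form a single system, even if the arcs use different readings. Thus $s$ specified patterns have disjoint failure arcs of sizes $T_1,\dots,T_s$ with probability at most
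$$\prod_{i=1}^sA^3\lambda^{T_i/2}.\tag{4}$$

The probability that some failure arc has size greater than $m/2$ is at most $r(m+1)A^3\lambda^{m/4}$. Discard this event. No remaining failure arc wraps around to the beginning of the window.

Suppose that at least $r/2$ patterns fail forwards. Select the first of them and a failure arc for it. Then select the first failing pattern whose end lies beyond this arc, and continue. The selected arcs are disjoint, and they contain the ends of all the forward-failing patterns. An arc of size $T$ contains at most
$$1+T/M\le21T/L$$
such ends. So the sizes satisfy $\sum_iT_i\ge Lr/42$.

Sum (4) over all choices of selected patterns and sizes that satisfy this inequality. The result is at most
$$\lambda^{Lr/168}\Big(1+A^3\sum_{T\ge1}\lambda^{T/4}\Big)^r\le2^{-r},$$
by (3). ∎

## 7. Proof of Theorem 1

By Proposition 6, except with exponentially small probability, $K_n$ has a locked $j$-lasso for every $j$. Suppose also that $g(K_n)\le cn/\log n$. Theorem 3 then gives a $1$-reading and a partition of $K_n$ into $s$ arcs, where
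$$s\le s_0:=24cn/\log n+1 .$$

Subdivide these arcs at the block boundaries, and introduce one unknown for each resulting subarc. Declare it free if its block is exceptional or contains one of the $s$ cut points. Each pair of arcs gives an equation $w(I)w(I')=1$ in $\Lambda$. Each singleton gives an equation $w(I)x=1$, with one extra free unknown $x$.

We obtain a solvable system with $T\ge m$ unknowns, at most $\delta m+3s$ of them free. This system is determined by the blocks that contain the cut points and by the pairing. For a given $s$ there are therefore at most $m^ss^s\le n^{2s}$ possible systems. By Lemma 5, the probability that any of these systems is solvable is at most
$$\sum_{s\le s_0}(A^3n^2)^s\lambda^{m/2}\le e^{49cn}\lambda^{m/2}$$
for large $n$. Since $m=\lfloor n/3\rfloor$, this is exponentially small when $c$ is small enough. Decreasing $c$ once more gives the stated bound. ∎

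The scale $n/\log n$ arises here for the same reason as in the stable commutator length of a random word [CW].
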